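\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem*{main}{Theorem}
\newtheorem*{maincor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Soliton resolution for a NLS with concentrated nonlinearity]{Soliton resolution for a NLS equation with concentrated nonlinearity in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger equation in $\R^3$ with a focusing power nonlinearity concentrated at a point. For every subcritical power $\sigma\in(0,1)$ and every finite energy datum, the solution is the sum of at most one standing wave, a free wave, and a remainder that tends to zero in the energy norm. The remainder also tends to zero in $L^2$ if a standing wave is present or the datum has finite variance. In particular, all standing waves are asymptotically stable in the energy space, with no weight on the data and no Fermi golden rule hypothesis. The main tool is a Liouville theorem for nonradiating solutions, proved by analytic continuation in time.
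\end{abstract}
\maketitle

\section{Introduction}

The equation studied here is
\begin{equation}\label{eq}
i\dot u=-\Delta\phi,\qquad u=\phi+\frac{q}{4\pi|x|},\qquad \phi(0)=-\nu|q|^{2\sigma}q,\qquad x\in\R^3,
\end{equation}
with $\nu>0$ and $0<\sigma<1$. The number $q$ is called the charge. The energy space $V$ consists of the functions $u=\phi+q/(4\pi|x|)\in L^2$ with $\nabla\phi\in L^2$, and
\[
\|u\|_V^2=\|\nabla\phi\|_{L^2}^2+|q|^2,\qquad E(u)=\tfrac12\|\nabla\phi\|_{L^2}^2-\tfrac{\nu}{2\sigma+2}|q|^{2\sigma+2}.
\]
The norm $\|\cdot\|_V$ does not control the $L^2$ norm. By \cite{ADFT}, each $u_0\in V$ gives a unique global weak solution. It is continuous in $V$ and in $L^2$, and it conserves $E$ and the $L^2$ norm. The standing waves are $e^{i(\gamma+\omega t)}\Phi_\omega$, where
\[
\Phi_\omega(x)=\Big(\frac{\sqrt\omega}{4\pi\nu}\Big)^{\frac1{2\sigma}}\frac{e^{-\sqrt\omega|x|}}{4\pi|x|},\qquad\omega>0.
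\]
We put $\Phi_0=0$ and write $U_t=e^{it\Delta}$.

Adami, Noja and Ortoleva proved asymptotic stability of $\Phi_\omega$ under small perturbations in a weighted space. They treated $\sigma<1/\sqrt2$ in \cite{ADO}, and $1/\sqrt2<\sigma<\sigma^*$ in \cite{ADO2}, for an unspecified $\sigma^*\le(\sqrt3+1)/(2\sqrt2)$. Related one-dimensional results are in \cite{BKKS,KKS}; see \cite{T} for a survey. The restrictions on $\sigma$ come from the linearization. It has a threshold resonance at $\sigma=1/\sqrt2$, and for larger $\sigma$ it has eigenvalues $\pm i\xi\omega$, where
\[
\xi=2\sigma\sqrt{1-\sigma^2}.
\]
As $\sigma\to1$, only harmonics of higher and higher order of this mode reach the continuous spectrum.

For large data, Komech and Komech \cite{KK} proved attraction to the set of standing waves for the Klein--Gordon equation with a point nonlinearity; see \cite{Ko} for dimension three. They use the Titchmarsh convolution theorem, which requires a bounded spectral gap and a polynomial nonlinearity. The Schr\"odinger case is posed as an open problem in \cite{KK2}. For Schr\"odinger equations with localized interactions, the general decompositions of \cite{LS,SS} leave a weakly localized component that is not identified with a standing wave. We prove the following.

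\begin{main}[Soliton resolution]
Let $\sigma\in(0,1)$ and $u_0\in V$. There exist $\omega_\infty\ge0$, $\psi_\infty\in H^1(\R^3)$ and a real $C^1$ function $\Theta$ with $\dot\Theta(t)\to\omega_\infty$ such that
\[
u(t)=e^{i\Theta(t)}\Phi_{\omega_\infty}+U_t\psi_\infty+r_\infty(t),
\]
and the following hold as $t\to+\infty$.

\textup{(a)} $\|r_\infty(t)\|_V\to0$, and $E(u_0)=E(\Phi_{\omega_\infty})+\frac12\|\nabla\psi_\infty\|_{L^2}^2$.

\textup{(b)} If $\omega_\infty>0$, or if $|x|u_0\in L^2$, then also $\|r_\infty(t)\|_{L^2}\to0$.
\end{main}

\begin{maincor}[Asymptotic stability]
Let $\sigma\in(0,1)$. If $E(u_0)<0$, then $\omega_\infty>0$, so $r_\infty(t)\to0$ in both $V$ and $L^2$. This applies to all data close to $e^{i\gamma}\Phi_{\omega_0}$, $\omega_0>0$, in these two norms. Moreover $\omega_\infty\to\omega_0$ as $u_0\to e^{i\gamma}\Phi_{\omega_0}$.
\end{maincor}

The range of powers is optimal, because standing waves are unstable for $\sigma\ge1$ \cite{ADO}. Two things are not proved here. First, we leave open the $L^2$ convergence when $\omega_\infty=0$ and the variance is infinite. Second, we give no decay rate and no expansion of $\Theta(t)-\omega_\infty t$, whereas \cite{ADO,ADO2} give such information for their data. Since the proof works on a half-line, it also gives global attraction for the one-dimensional equation $i\psi_t+\psi_{xx}+\delta_0|\psi|^{2\sigma}\psi=0$, $0<\sigma<1$.

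Part (a) is proved in Sections \ref{s2} and \ref{s3}. As in \cite{KK}, we show that limits of time translates of the charge have no spectrum at radiating frequencies. The new ingredient is Theorem \ref{liou}, which classifies these limits. It must use the form of the nonlinearity, since a prescribed periodic coupling can support nonradiating solutions \cite{CCLR}. Part (b), proved in Sections \ref{s4} and \ref{s5}, excludes mass drifting to zero frequency. It uses modulation, as in \cite{SW,BKKS}, around profiles that contain the internal mode, an idea related to the refined profiles of \cite{CM}. Two explicit computations are deferred to the appendices.

\section{The equation for the charge}\label{s2}

\subsection{Reduction to the half-line}
Multiplying $u$ by a constant, we assume $4\pi\nu=1$. The component of $u$ orthogonal to radial functions has no charge and evolves by $U_t$. We absorb it in $\psi_\infty$ and assume $u$ radial. Then $v=4\pi|x|u$ is a function on $(0,\infty)$ with $\|v\|_2^2=4\pi\|u\|_{L^2}^2$ and $\|v_x\|_2^2=4\pi\|\nabla\phi\|_{L^2}^2$. It solves
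\begin{equation}\label{half}
iv_t=-v_{xx},\qquad v(0,t)=q(t),\qquad v_x(0,t)=-p(t),\qquad p:=|q|^{2\sigma}q,
\end{equation}
in the sense that $i\frac d{dt}\int vf=\int v_xf'-pf(0)$ for all $f\in H^1(0,\infty)$. The group $U_t$ becomes the Dirichlet group $S_t$. The energy becomes $\mathcal E(v)=8\pi E(u)=\|v_x\|_2^2-|q|^{2\sigma+2}/(1+\sigma)$, and $\Phi_\omega$ becomes $\varphi_\omega=\omega^{1/4\sigma}e^{-\sqrt\omega x}$, with
\begin{equation}\label{ME}
\|\varphi_\omega\|_2^2=\tfrac12\omega^{\frac{1-\sigma}{2\sigma}},\qquad \mathcal E(\varphi_\omega)=-\tfrac{1-\sigma}{2(1+\sigma)}\,\omega^{\frac{1+\sigma}{2\sigma}}.
\end{equation}
Since $|q|^2\le2\|v\|_2\|v_x\|_2$ and $\sigma<1$, $v$ is bounded in $H^1$. By \eqref{half} it is then uniformly H\"older continuous in $L^2$. Hence $q$ is bounded and uniformly continuous on $\R$.

\subsection{The spectrum of the charge}
Put $D=-i\partial_t$ and $\hat f(\tau)=\int e^{-i\tau t}f\,dt$. The \emph{spectrum} of $f$ is the support of $\hat f$. We set $\sqrt\tau=-i\sqrt{|\tau|}$ for $\tau<0$, and $\Lambda=\sqrt D$. The operator $\Lambda$ and its transpose map Schwartz functions into $L^1$, so $\Lambda$ acts on bounded functions by duality.

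\begin{lemma}\label{spec}
One has $\hat p=\sqrt\tau\,\hat q$ on $\tau>0$. If $\chi$ is smooth and $\|\chi\|_\infty+\|\dot\chi\|_1+\|\dot\chi\|_2\le M$, then $\widehat{\chi p}$ and $\widehat{\chi q}$ are functions on $\tau<0$, and
\[
\|\chi p-\Lambda(\chi q)\|_{\dot H^{-1/4}}^2+\int_{-\infty}^0\Big(|\tau|^{-\frac12}|\widehat{\chi p}|^2+(|\tau|^{\frac12}+|\tau|^{\frac32})|\widehat{\chi q}|^2\Big)d\tau\le C(v,M).
\]
\end{lemma}

\begin{proof}
Let $Tf(\kappa)=\int_0^\infty e^{-\kappa x}f\,dx$. By \eqref{half}, $(D-\kappa^2)Tv=p-\kappa q$, and $Tv_x=\kappa Tv-q$. For $\chi\in C_c^\infty$, $\tau=\kappa^2\in\R$ and $\Re\kappa\ge0$ this gives
\begin{equation}\label{green}
\widehat{\chi p}-\kappa\widehat{\chi q}=i\int\dot\chi e^{-i\tau t}\,Tv\,dt,\qquad
\kappa\widehat{\chi p}-\widehat{\chi Dq}=i\int\dot\chi e^{-i\tau t}\,Tv_x\,dt.
\end{equation}
The map $T$ is bounded from $L^2(0,\infty)$ to $L^2$ of each of the rays $\kappa>0$ and $\pm i\kappa>0$; on the last two rays \eqref{green} holds as an $L^2$ limit. So the right sides are bounded in $L^2(|\tau|^{-1/2}d\tau)$. For $\tau<0$ both signs of $\kappa$ are allowed, so each of the four terms on the left is bounded separately. Finally $\tau\widehat{\chi q}=\widehat{\chi Dq}-i\widehat{\dot\chi q}$, and $\dot\chi q$ is bounded in $L^1\cap L^2$. This proves the estimate for $\chi\in C_c^\infty$.

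For general $\chi$, use $\chi(t)\chi_1(t/R)$ with $\chi_1\in C_c^\infty$ equal to $1$ near $0$, and take weak limits as $R\to\infty$. For the first assertion, take $\chi=\chi_1(t/R)$ in the first identity of \eqref{green} and integrate against $f\in C_c^\infty(0,\infty)$. The right side tends to zero, because $\int f(\tau)e^{-i\tau t-\sqrt\tau x}d\tau\to0$ in $L^2_x$ as $|t|\to\infty$.
\end{proof}

\subsection{The free wave}
Let $\chi$ be smooth, equal to $1$ for large $t$ and constant for very negative $t$. Write
\[
\chi q=q_-+q_+,\qquad \hat q_-=\mathbf 1_{\tau<0}\,\widehat{\chi q}.
\]
By Lemma \ref{spec}, $q_-\in\dot H^{1/4}\cap\dot H^{3/4}$, so $q_-\in L^4$ and $q_-$ vanishes at infinity. The function $q_+$ is bounded and has spectrum in $[0,\infty)$.

Fix a smooth $\vartheta$ equal to $(1+\tau)^{-1}$ for $|1+\tau|\ge\frac12$. Its convolution kernel is integrable and decays rapidly. For $k>0$ put
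\[
w(k,t)=k^{-1}\,[\vartheta(D/k^2)q_+](t),\qquad \tilde v(k,t)=\int_0^\infty v(x,t)\sin kx\,dx.
\]

\begin{lemma}\label{free}
There is a function $F$, independent of $\chi$, such that $(1+k)F\in L^2(0,\infty)$ and, in $L^2(dk)$ as $t\to+\infty$,
\[
\tilde v=e^{-ik^2t}F+w+o(1),\qquad \int_0^\infty v_x\cos kx\,dx=e^{-ik^2t}kF+(kw-q_+)+o(1).
\]
\end{lemma}

\begin{proof}
We have $(D+k^2)\tilde v=kq$, $(D+k^2)w=kq_+$ and $\int v_x\cos kx\,dx=k\tilde v-q$. Put $F_0=e^{ik^2t}(\tilde v-w)$ and $F_1=kF_0-e^{ik^2t}q_-$. For large $t$,
\[
\partial_tF_0=ike^{ik^2t}q_-,\qquad \partial_tF_1=-e^{ik^2t}\dot q_-.
\]
So the increments of $F_0$ and $F_1$ over $[t,t']$ are bounded in $L^2(dk)$ by $C\|\mathbf 1_{[t,t']}q_-\|_{\dot H^{1/4}}$ and $C\|\mathbf 1_{[t,t']}\dot q_-\|_{\dot H^{-1/4}}$. Indicators of intervals are uniformly bounded multipliers on $\dot H^s$ for $|s|<\frac12$. By density, both bounds tend to zero as $t,t'\to\infty$. Thus $F_0-F\to0$ and $F_1-kF\to0$ in $L^2$ for some $F$.

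On compact subsets of $k>0$, the functions $w(\cdot,t)$ are bounded and equicontinuous. By the Riemann--Lebesgue lemma, $F$ and $kF$ are therefore the local weak limits of $e^{ik^2t}\tilde v$ and $e^{ik^2t}(k\tilde v-q)$. These are bounded in $L^2$ and do not involve $\chi$.
\end{proof}

Let $v_\infty\in H^1_0(0,\infty)$ be the function with sine transform $F$. It defines the radial part of $\psi_\infty$.

\section{Nonradiating solutions}\label{s3}

\subsection{A Liouville theorem}

\begin{theo}\label{liou}
Let $\sigma>0$. Let $q$ be bounded and continuous on $\R$, with spectrum in $[0,\infty)$, and suppose that $\Lambda q=|q|^{2\sigma}q$. Then $q(t)=\omega^{1/4\sigma}e^{i(\gamma+\omega t)}$ for some $\omega\ge0$ and $\gamma\in\R$.
\end{theo}

\begin{proof}
Assume $q\not\equiv0$. Both $q$ and $p=|q|^{2\sigma}q$ have spectrum in $[0,\infty)$. They therefore extend to bounded holomorphic functions in the upper half-plane $\C_+$, continuous up to $\R$, and $|q'(t)|\le C/\Im t$. For $t\in\C_+$,
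\begin{equation}\label{abel}
p(t)=\frac1{\sqrt\pi}\int_{i\infty}^tq'(s)\,[-i(s-t)]^{-1/2}\,ds,
\end{equation}
with the principal branch, along the vertical ray. Indeed, this holds for $e^{i\tau t}$ and its image under $\Lambda$ when $\tau\ge0$. It follows for $q(t)(1-i\varepsilon t)^{-2}$ by Fourier inversion, and then for $q$ by letting $\varepsilon\to0$.

\texttt{Step 1: reflection.}
The set $Z$ of real zeros of $q$ is closed and has measure zero. The function $W=p/q$ is meromorphic in $\C_+$ and has the positive boundary values $|q|^{2\sigma}$ on $\R\setminus Z$. By reflection it is meromorphic in $\C\setminus Z$.

Put $q^\#(t)=\overline{q(\bar t)}$. Just below a point of $\R\setminus Z$, the function $W^{1/\sigma}/q^\#$ is holomorphic and has boundary values $q$. So $q$ continues across $\R\setminus Z$. Its logarithmic derivative extends to a single-valued meromorphic function in $\C\setminus Z$, given in the lower half-plane by
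\begin{equation}\label{logder}
\frac{q'}q=\frac{W'}{\sigma W}-\frac{(q^\#)'}{q^\#}.
\end{equation}
Let $\Sigma$ be the countable set formed by the zeros of $pq$ in $\C_+$ and their conjugates. Then $q$ continues along every path avoiding $Z\cup\Sigma$. Any two branches differ by a constant factor, and $Wq$ is the corresponding continuation of $p$.

\texttt{Step 2: $q$ is entire.}
Let $\mathcal G=\{|t|<R\}\cup\{|\Re t|<R,\ \Im t>0\}$. For almost every $R$, the boundary $\partial\mathcal G$ avoids $Z\cup\Sigma$; fix such an $R$. Let $\Gamma_1,\Gamma_2$ be the left and right halves of $\partial\mathcal G$, each running down to $-iR$, and prolong both slightly along the negative imaginary axis. Let $q_j$ be the continuation of $q$ along $\Gamma_j$. Near $-iR$ we have $q_1=\lambda q_2$ for a constant $\lambda$.

Formula \eqref{abel} persists along $\Gamma_j$, with $Wq_j$ on the left and the integral of $q_j'$ taken along $\Gamma_j$. To see this, note that the paths descend, so the principal branch is the continuous one. Split the integral at a point $t_0$ shortly before $t$. The first part is locally holomorphic in $t$. So is the second, after the substitution $s=t_0+\theta(t-t_0)$. The identity theorem now applies.

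Orient $\partial\mathcal G$ counterclockwise, and set $g=q_1'$ on its left half and $g=\lambda q_2'$ on its right half. Take $t=-iy$ with $y$ slightly larger than $R$, and subtract $\lambda$ times the formula on $\Gamma_2$ from the formula on $\Gamma_1$. The common segment cancels, and $Wq_1-\lambda Wq_2=0$. Hence
\[
0=\int_{\partial\mathcal G}g(s)[-i(s-t)]^{-1/2}ds=\frac1{\sqrt\pi}\int_0^\infty e^{-y\tau}J(\tau)\frac{d\tau}{\sqrt\tau},\qquad J(\tau)=\int_{\partial\mathcal G}g(s)e^{i\tau s}ds.
\]
The integrals converge absolutely because $g=O(1/\Im s)$ at infinity. Uniqueness for the Laplace transform gives $J=0$. Consequently the Cauchy integral
\[
\mathcal C(t)=\frac1{2\pi i}\int_{\partial\mathcal G}\frac{g(s)}{s-t}\,ds
\]
vanishes for $\Im t<-R$, where it equals $-\frac1{2\pi}\int_0^\infty e^{-i\tau t}J\,d\tau$. It then vanishes on the whole exterior of $\mathcal G$, which is connected.

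By the jump formula, the interior boundary values of $\mathcal C$ equal $g$. On the left vertical side $g=q'$, so $\mathcal C$ is a holomorphic extension of $q'$ to $\mathcal G$. Since $R$ can be arbitrarily large, $q$ is entire. By \eqref{abel}, so is $p$.

\texttt{Step 3: $W$ is constant.}
Now $W$ is meromorphic in $\C$. By \eqref{logder}, its order at each point is $\sigma$ times that of $qq^\#$, so $W$ is entire. Consider the inner--outer factorizations in $\C_+$ \cite[Ch.~II]{G},
\[
q=e^{i\omega t}B_qO_q,\qquad p=e^{i\omega't}B_pO_p.
\]
Here $B_q,B_p$ are Blaschke products, and there is no other singular factor because $p$ and $q$ are entire. As $W$ has no poles, $B_q$ divides $B_p$. The bound $|q|\le Ce^{-\omega\Im t}$ and \eqref{abel} give the same bound for $p$ when $\Im t\ge1$, so $\omega'\ge\omega$. Therefore
\[
|W|\le|O_p/O_q|=|O_q|^{2\sigma}\le\|q\|_\infty^{2\sigma}\qquad\text{in }\C_+.
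\]
By symmetry $W$ is bounded in $\C$, hence constant. Then $qq^\#$ is a nonzero constant, so $B_q$ and $O_q$ are constant and $q=ce^{i\omega t}$. The equation gives $\sqrt\omega=|c|^{2\sigma}$.
\end{proof}

\subsection{Proof of part (a)}
Take $\chi\equiv1$. Every sequence $t_n\to\infty$ has a subsequence along which $q(t_n+\cdot)$ converges locally uniformly. The limit is also that of $q_+(t_n+\cdot)$, so its spectrum lies in $[0,\infty)$. Since $p-\Lambda q\in\dot H^{-1/4}$, the translates of $p-\Lambda q$ tend weakly to zero. By Theorem \ref{liou}, the limit is $\omega^{1/4\sigma}e^{i(\gamma+\omega t)}$.

The function $p$ is bounded and $\hat q_+=\tau^{-1/2}\hat p$ on $\tau>0$, so $q_+$ is uniformly H\"older of exponent $\frac12$. As $\vartheta(0)=1$, this gives $|kw-q_+|\le C\min(1,k^{-1})$. By dominated convergence,
\[
(kw-q_+)(\cdot,t_n)\to-e^{i\gamma}\omega^{1/4\sigma}\frac{\omega}{k^2+\omega}\quad\text{in }L^2(dk).
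\]
The right side is the cosine transform of $e^{i\gamma}\varphi_\omega'$. Lemma \ref{free} thus gives
\[
\partial_x\big(v(t_n)-S_{t_n}v_\infty\big)\to e^{i\gamma}\varphi_\omega'\ \text{ in }L^2,\qquad q(t_n)\to e^{i\gamma}\varphi_\omega(0).
\]
Since $S_tv_\infty\rightharpoonup0$ in $H^1$, energy conservation yields $\mathcal E(v)=\mathcal E(\varphi_\omega)+\|v_\infty'\|_2^2$. By \eqref{ME} this determines $\omega=:\omega_\infty$, independently of the sequence.

If $\omega_\infty=0$, take $\Theta=0$. Otherwise $q$ has a continuous argument $\theta$ for large $t$, and $\theta(t+s)-\theta(t)\to\omega_\infty s$ locally uniformly. Take $\Theta(t)=\int_0^1\theta(t+s)ds-\omega_\infty/2$ for large $t$. This proves (a). \qed

\medskip
Let $r=v-e^{i\Theta}\varphi_{\omega_\infty}-S_tv_\infty$. It is bounded in $L^2$. Since $k\tilde r=r(0)+\int r_x\cos kx\,dx$, part (a) gives $\tilde r\to0$ in $L^2(\lambda,\infty)$ for each $\lambda>0$. So $r$ is asymptotically orthogonal to the other two terms, and
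\begin{equation}\label{mass}
\lim_{t\to\infty}\|r(t)\|_2^2=\|v\|_2^2-\|\varphi_{\omega_\infty}\|_2^2-\|v_\infty\|_2^2.
\end{equation}
In particular $\|\Phi_{\omega_\infty}\|_{L^2}\le\|u_0\|_{L^2}$, while $E(\Phi_{\omega_\infty})\le E(u_0)$ by (a). By \eqref{ME}, these inequalities bound $\omega_\infty$ from above and below. The Corollary therefore follows from the Theorem.

\section{Modulation equations}\label{s4}

In this section $\omega_\infty>0$. Using the scaling $v\mapsto\lambda^{1/2\sigma}v(\lambda x,\lambda^2t)$, we assume $\omega_\infty=1$. Thus
\begin{equation}\label{near}
e^{-i(\Theta(t)+s)}q(t+s)\to1\quad\text{locally uniformly in $s$, as }t\to\infty.
\end{equation}
The aim is to control the frequencies of $q$ near $0$. We distinguish three cases:
\begin{itemize}
\item the \emph{threshold} case $\sigma=1/\sqrt2$, in which $\xi=1$;
\item the \emph{resonant} case, in which $\sigma>1/\sqrt2$ and $\xi=1/m$ for an integer $m\ge2$;
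\item the \emph{nonresonant} case, comprising all other $\sigma$.
\end{itemize}
For a function of $s\in\R$, the notation $h=\cO(c)$ means $|h(s)|\le Cc\langle s\rangle^C$. Convolution with an integrable, rapidly decaying kernel preserves such bounds.

\subsection{The linearized equation}
For $\tau\le1$ put
\[
\alpha(\tau)=\sqrt{2-\tau}-1-\sigma,\qquad\beta=-(1+\sigma)\alpha-\sigma^2,\qquad \mathcal D=\alpha\sqrt\tau+\beta.
\]
On $[0,1]$ one has $\mathcal D=\frac12(\varsigma-2)(\varsigma-2\sigma)$, where $\varsigma=\sqrt\tau+\sqrt{2-\tau}$. So $\mathcal D$ has a double zero at $1$. Its only other zero on $[0,1]$ is $1-\xi$, which is present when $\sigma\ge1/\sqrt2$ and simple when $\sigma>1/\sqrt2$.

Fix $\delta\in(0,\frac18)$ with the following two properties. On $[-4\delta,4\delta]$ one has $|\mathcal D|\ge c>0$, or $|\mathcal D|\ge c|\tau|^{1/2}$ in the threshold case. If $\sigma\ge1/\sqrt2$, this interval contains no nonzero point of $1+\xi\mathbb Z$.

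We replace the relation $p=\Lambda q$ by one with smooth symbols.

\begin{lemma}\label{symb}
There are smooth functions $A,B$ on $\R$, real if $\sigma\ge1/\sqrt2$, such that:
\begin{itemize}
\item $(A,B)=(1,\tau^{-1/2})$ for $\tau\ge\delta$, and $(A,B)=(1,0)$ for very negative $\tau$;
\item $\alpha A+\beta B\ne0$ on $(-\infty,\delta]$, except that in the threshold case it has a simple zero at $0$, with $A(0)=0$ and $B(0)=1$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $(\alpha,\beta)\ne(0,0)$, the real pairs $(A,B)$ giving $\alpha A+\beta B$ a prescribed sign form a half-plane. Local choices can thus be glued by a partition of unity. Also $\alpha>0$ for very negative $\tau$.

If $\sigma>1/\sqrt2$, the sign at $\tau=\delta$ is positive, and we keep it. If $\sigma<1/\sqrt2$, it is negative. We then keep it until we reach $(-1,0)$, and rotate this pair to $(1,0)$ by a phase factor. In the threshold case $\alpha(0)<0=\beta(0)$. Taking $(A,B)=(C\tau,1)$ near $0$, with $C$ large, gives a simple zero, with negative sign on its right and positive sign on its left.
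\end{proof}

Define
\[
\mathcal Lh=A(1+D)h-B(1+D)\big((1+\sigma)h+\sigma\bar h\big).
\]
It acts on $(h,\bar h)$ through a $2\times2$ symbol $L(\eta)$, and $L-I$ is a symbol of order $-\frac12$. For $\tau=1+\eta\le1$,
\[
\det L(\eta)=\overline{\det L(-\eta)}=(2-\tau)^{-1/2}(\alpha A+\beta B)(\tau).
\]
Thus $\det L$ has a double zero at $0$, simple zeros at $\pm\xi$ if $\sigma\ge1/\sqrt2$, and no others. Consequently the polynomially bounded kernel of $\mathcal L$ is spanned over $\R$ by $i$, $is+\frac1{4\sigma}$ and, if $\sigma\ge1/\sqrt2$, the functions
\[
aze^{i\xi s}+b\bar ze^{-i\xi s}\quad(z=1,i),\qquad a=\frac1{\sqrt{1+\xi}-1},\quad b=\frac1{\sqrt{1-\xi}-1}.
\]
Choose a dual basis $\ell_j(h)=\Re\int\bar f_jh\,ds$, where the $f_j$ are Schwartz functions with spectrum within distance $\delta$ of the zeros of $\det L$. Write $\ell=(\ell_j)$.

\begin{lemma}\label{lin}
Let $h$ be polynomially bounded, with $\ell(h)=0$.

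\textup{(i)} If $\mathcal Lh=\cO(c)$, then $h=\cO(c)$.

\textup{(ii)} If $\sigma>1/\sqrt2$ and $\mathcal Lh=G+\cO(c)$, where $G$ is bounded with spectrum in $(-\infty,\delta-1]$, then $|\ell(h')|+|\ell(ih)|\le Cc$.
\end{lemma}

\begin{proof}
By a partition of unity, $L^{-1}$ is the sum of $I$, a smooth symbol of order $-\frac12$, and terms $(\eta-\eta_0)^{-2}M(\eta)$ with $M\in C_c^\infty$. Realize $(D-\eta_0)^{-1}$ by integration from $s=0$. This gives a right inverse of $\mathcal L$ that preserves the bounds $\cO(c)$. So $h$ is $\cO(c)$ up to an element of the kernel, and $\ell(h)=0$ shows that this element is $\cO(c)$ too.

For (ii), $\mathcal Lh_G=G$ has a solution with spectrum in $|\eta|\ge1-\delta$. This set is disjoint from the spectra of the $f_j$. Apply (i) to $h-h_G$.
\end{proof}

We also need an identity. Suppose $\tilde h=(1+\sigma)h+\sigma\bar h+N$, and $\tilde h=\sqrt{1+D}\,h$ at positive frequencies. At negative frequencies, the conjugate equation reads $\alpha(1+D)\bar h=\sigma h+\bar N$. Eliminating $\bar h$ gives, for every $f\in C_c^\infty(-\infty,1)$,
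\begin{equation}\label{schur}
(f\alpha)(1+D)\tilde h+(f\beta)(1+D)h=(f\alpha)(1+D)N+\sigma f(1+D)\bar N.
\end{equation}

\subsection{Periodic profiles}

\begin{prop}\label{prof}
Let $\sigma\ge1/\sqrt2$. For $(\omega,\rho)$ near $(1,0)$, $\rho\ge0$, there are $\Omega=\xi\omega+O(\rho^2)$ and $\cU(\varphi)=\sum c_ne^{in\varphi}\in C^2$, with real $c_n$, both smooth in $(\omega,\rho)$, with the following properties. Writing $|\cU|^{2\sigma}\cU=\sum P_ne^{in\varphi}$, one has
\begin{equation}\label{harm}
A(\omega+n\Omega)c_n=B(\omega+n\Omega)P_n\qquad(n\in\mathbb Z).
\end{equation}
In the resonant case, the equation for $n=-m$ is replaced by $P_{-m}=\kappa c_{-m}$, where $\kappa=\sqrt{\omega-m\Omega}$ is smooth and comparable to $\rho$. At $\rho=0$, $\cU=\omega^{1/4\sigma}$ and $\partial_\rho\cU$ contains only the harmonics $\pm1$. If also $\omega=1$, then $\partial_\rho\cU=ae^{i\varphi}+be^{-i\varphi}$.
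\end{prop}

\begin{proof}
Work in the Banach algebra of real sequences with $\sum\langle n\rangle^2|c_n|<\infty$. In the resonant case, first regard $\kappa$ as an independent small parameter. The equations define a smooth map, which vanishes at $\cU=\omega^{1/4\sigma}$.

At $\omega=1$, $\Omega=\xi$, $\kappa=0$, the differential acts on $c_0$ by the factor $-2\sigma$ and on $(c_n,c_{-n})$ by $L(n\xi)$. In the resonant case the block $n=m$ is replaced by one whose determinant is a nonzero multiple of $\beta(0)\neq0$. The blocks with $n\ge2$ are uniformly invertible, and the determinant of the block $n=1$ has a simple zero in $\Omega$. The theorem on bifurcation from a simple eigenvalue \cite{CR}, with parameters $\omega,\kappa$, gives a smooth branch.

We parametrize the branch by the first Fourier coefficient $\rho$ of $|\cU|^{2\sigma}$; note that $\sigma(a+b)=1$. The shift $\varphi\mapsto\varphi+\pi$ shows that $\Omega$ is even in $\rho$. By scaling, $\Omega=\xi\omega$ at $\rho=0$. So $\Omega=\xi\omega+\rho^2\Omega_2(\omega,\kappa,\rho)$. In the resonant case $\Omega_2(1,0,0)<0$ by Appendix \ref{appB}, and we solve $\kappa=\rho\sqrt{-m\Omega_2}$ by the implicit function theorem.
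\end{proof}

For $\mu=(\gamma,\omega,z)$ with $z=\rho e^{i\varphi}$, put
\[
Q_\mu(s)=e^{i(\gamma+\omega s)}\cU(\varphi+\Omega s),\qquad P_\mu=|Q_\mu|^{2\sigma}Q_\mu,\qquad X(\mu)=(\omega,0,i\Omega z).
\]
If $\sigma<1/\sqrt2$, we omit $z$ and take $\cU=\omega^{1/4\sigma}$.

Up to a term linear in $z,\bar z$, the function $\cU-\omega^{1/4\sigma}$ is divisible by $\rho^2$. Hence $Q_\mu(s)$ is $C^{1,1}$ in $\mu$, with $|\partial_\mu Q_\mu(s)|\le C\langle s\rangle$. The flow of $X$ translates $Q_\mu$ in $s$, and its time-$s$ map has Lipschitz constant at most $C\langle s\rangle$. At $\mu=(0,1,0)$, the derivatives $e^{-is}\partial_\mu Q_\mu$ form the above basis of $\ker\mathcal L$.

\subsection{Equations for the parameters}
For given $t$ and $\mu$, put
\[
h(s)=e^{-i(\gamma+s)}\big(q(t+s)-Q_\mu(s)\big),\qquad \tilde h(s)=e^{-i(\gamma+s)}\big(p(t+s)-P_\mu(s)\big).
\]
By \eqref{near}, $\ell(h)\to0$ at $\mu=(\Theta(t),1,0)$, and near that point $\partial_\mu\ell(h)$ is close to $-I$. So for large $t$ the condition $\ell(h)=0$ defines a $C^1$ function $\mu(t)$ with $\mu(t)-(\Theta(t),1,0)\to0$.

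Given a small $\varepsilon>0$, choose $T_0\ge1$ such that, for $t\ge T_0$,
\[
|\omega-1|+\rho\le\varepsilon,\qquad |e^{-i(\gamma+s)}q(t+s)-1|\le\varepsilon\langle s\rangle.
\]
In this section, constants $C$ and those implicit in $\cO$ do not depend on $\varepsilon$, $T_0$ or $t$.

Differentiating $\ell(h)=0$ in $t$ gives the modulation equations
\[
\partial_\mu\ell(h)\,(\dot\mu-X(\mu))=-\ell\big(h'+i(1-\omega)h\big).
\]
Hence
\begin{equation}\label{drift}
d(t):=|\dot\mu-X(\mu)|\le C\big(|\ell(h')|+|\ell(ih)|\big).
\end{equation}
Let $e(t)=|h(0)|+d(t)$ for $t\ge T_0$, and $e(t)=1$ for $t<T_0$. For a function $f$, define the majorant
\[
f^*(t)=\sup_s\,(1+|s|)^{-3}|f(t+s)|,\qquad\text{so that }(f^*)^*=f^*.
\]
If $t,t+s\ge T_0$, then $\mu(t+s)$ differs from the time-$s$ flow of $\mu(t)$ by at most $C\langle s\rangle|\int_t^{t+s}d|$. If $t+s<T_0$, then $e^*(t)\ge(1+|s|)^{-3}$. It follows that
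\begin{equation}\label{hN}
h=\cO(e^*(t)),\qquad N:=\tilde h-(1+\sigma)h-\sigma\bar h=\cO(\varepsilon e^*(t)).
\end{equation}

Fix $\zeta\in C_c^\infty(-3\delta,3\delta)$ equal to $1$ on $[-2\delta,2\delta]$, and $\zeta_1\in C_c^\infty(-4\delta,4\delta)$ equal to $1$ on $\operatorname{supp}\zeta$. For a symbol $M$, write $M^\flat=(\zeta_1M)(D)$.

In the resonant case and for $t\ge T_0$, define $y(t)$ by
\[
\zeta(D)Q_{\mu(t)}(s)=y(t)e^{i\kappa^2s}.
\]
This is the harmonic $-m$ of $Q_{\mu(t)}$. In the other cases, and for $t<T_0$, put $y=\kappa=0$. As a function of $\mu$, $y$ is $O(\rho^2)$ and has gradient $O(\rho)$. Therefore, for $t\ge T_0$,
\begin{equation}\label{y}
|y|\le C\kappa^2,\qquad|(D-\kappa^2)y|\le C\kappa d,\qquad|\dot\kappa|\le Cd.
\end{equation}
Comparing $\mu(t+s)$ with the flow as before, we also get
\begin{equation}\label{freeze}
y(t+s)-y(t)e^{i\kappa(t)^2s}=\cO(\varepsilon e^*(t)),
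\end{equation}
and the same with $y$ replaced by $\kappa y$. Finally put
\[
q_\flat=\zeta(D)q-y,\qquad p_\flat=\zeta(D)p-\kappa y,\qquad g_\flat=A^\flat q_\flat-B^\flat p_\flat.
\]

\begin{prop}\label{local}
If $\varepsilon$ is small, there is $f\in L^2(T_0,\infty)$ such that, for $t\ge T_0$,
\begin{align}
e^*&\le Cg_\flat^*+f,\label{l1}\\
|\alpha^\flat p_\flat+\beta^\flat q_\flat|&\le C\varepsilon e^*+f.\label{l2}
\end{align}
Moreover, $d\le C\varepsilon e^*$ in the resonant case, and $\rho^2\le C\varepsilon e^*+f$ in the threshold case.
\end{prop}

\begin{proof}
By Lemma \ref{spec}, $g=A(D)q-B(D)p$ has spectrum in $(-\infty,\delta]$, and $g_0=(1-\zeta(D))g\in H^{3/4}$. Since $\frac34>\frac12$, it follows that $g_0^*\in L^2$. Subtracting the equation for $Q_\mu$ gives
\[
\mathcal Lh=G+B(1+D)N,\qquad G=e^{-i(\gamma+s)}\big(g(t+s)-(A(D)Q_\mu-B(D)P_\mu)(s)\big).
\]
By \eqref{harm}, $A(D)Q_\mu-B(D)P_\mu$ vanishes, except for the harmonic $-m$ in the resonant case. So $G$ has spectrum in $(-\infty,\delta-1]$. In the resonant case, Lemma \ref{lin}(ii), \eqref{drift} and \eqref{hN} give $d\le C\varepsilon e^*$.

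By \eqref{freeze}, $G=\cO(g_0^*+g_\flat^*+\varepsilon e^*)$ in all cases. Lemma \ref{lin}(i) and \eqref{drift} then give, on all of $\R$,
\[
e\le C(g_0^*+g_\flat^*+\varepsilon e^*)+\mathbf 1_{t<T_0}.
\]
Taking majorants and absorbing $C\varepsilon e^*$, which is finite, proves \eqref{l1}.

Next apply \eqref{schur} with the cutoff $\zeta$, at $s=0$. Its right side is $O(\varepsilon e^*)$. In the nonresonant case $\zeta(D)Q_\mu=\zeta(D)P_\mu=0$, and \eqref{l2} follows. In the resonant case it follows from \eqref{freeze}.

In the threshold case there is an additional term $\alpha(\tau)P_{-1}+\beta(\tau)c_{-1}$, with $\tau=\omega-\Omega=O(\rho^2)$. It is $O(\rho^3)$, by \eqref{harm} and $A(0)=\beta(0)=0$. To bound $\rho$, apply \eqref{schur} with a cutoff supported near $\tau=-1$. The terms containing $q$ and $p$ are then square integrable in $t$, by Lemma \ref{spec}. Thus
\[
|\alpha(\omega-2\Omega)P_{-2}+\beta(\omega-2\Omega)c_{-2}|\le C\varepsilon e^*+f
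\]
for some $f\in L^2$. By Appendix \ref{appA}, the left side is at least $c\rho^2$. This proves the bound on $\rho^2$, and hence \eqref{l2}.
\end{proof}

\subsection{Uniform bound for the majorant}
The resonant case needs the following estimate.

\begin{lemma}\label{dtn}
Let $Y\in C^1$ with $Y,\dot Y\in L^1\cap L^2$, and let $\kappa\ge0$ be bounded and Lipschitz on the support of $Y$. If $|(D-\kappa^2)Y|\le\kappa H$ and $|\dot\kappa Y|\le\kappa^2H$, then $\|\Lambda Y-\kappa Y\|_2\le C\|H\|_2$.
\end{lemma}

\begin{proof}
Write $\sqrt\tau-\kappa=(\tau-\kappa^2)/(\sqrt\tau+\kappa)$ and integrate by parts. For $\tau\ne0$, the Fourier transform of $\Lambda Y-\kappa Y$ is
\[
\int e^{-i\tau t}\Big(\frac{(D-\kappa^2)Y}{\sqrt\tau+\kappa}+\frac{i\dot\kappa Y}{(\sqrt\tau+\kappa)^2}\Big)dt.
\]
For $j=1,2$, the kernel of $(1+\Lambda)^{-j}$ is $O(\min(|t|^{-1/2},|t|^{-3/2}))$, by dyadic decomposition of the symbol. So for constant $\kappa>0$, the adjoints of $\kappa^j(\kappa+\Lambda)^{-j}$ are dominated pointwise by the Hardy--Littlewood maximal operator $\mathbf M$, uniformly in $\kappa$. Hence $|(\Lambda Y-\kappa Y,F)|\le C\int H\,\mathbf MF$ for $F\in L^2$. The maximal theorem concludes the proof.
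\end{proof}

\begin{prop}\label{L2}
If $\varepsilon$ is small, then $e^*\in L^2(T_0,\infty)$.
\end{prop}

\begin{proof}
Let $\chi_0$ be smooth, equal to $0$ for $t\le T_0+1$ and to $1$ for $t\ge T_0+2$. For $R\ge1$ put
\[
\chi=\chi_0\langle t/R\rangle^{-2},\qquad \mathcal N=\|\chi e^*\|_2<\infty,\qquad \mathsf q=\zeta(D)(\chi q)-\chi y,\qquad \mathsf p=\zeta(D)(\chi p)-\chi\kappa y.
\]
Below, $C_1$ may depend on $T_0$ but not on $R$. The commutator of $\chi$ with a Schwartz convolution maps $L^\infty$ to $L^2$ with norm at most $C\|\dot\chi\|_2\le C_1$. So \eqref{l2} gives
\begin{equation}\label{u1}
\|\alpha^\flat\mathsf p+\beta^\flat\mathsf q\|_2\le C\varepsilon\mathcal N+C_1.
\end{equation}
Next,
\[
\mathsf p-\Lambda\mathsf q=\zeta(D)\big(\chi p-\Lambda(\chi q)\big)+(\Lambda-\kappa)(\chi y).
\]
The first term is bounded in $L^2$ by Lemma \ref{spec}. The second occurs only in the resonant case. There, by \eqref{y}, Lemma \ref{dtn} applies with $H=C(\chi d+|\dot\chi|)$, and $d\le C\varepsilon e^*$. Therefore
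\begin{equation}\label{u2}
\|\mathsf p-\Lambda\mathsf q\|_2\le C\varepsilon\mathcal N+C_1.
\end{equation}
Together, \eqref{u1} and \eqref{u2} bound $\|\mathcal D^\flat\mathsf q\|_2$. On $\operatorname{supp}\zeta_1$ we have $|A-B\sqrt\tau|\le C|\mathcal D|$, also in the threshold case, where $A(0)=0$. Using \eqref{u2} and the commutator bound again,
\[
\|\chi g_\flat\|_2\le\|A^\flat\mathsf q-B^\flat\mathsf p\|_2+C_1\le C\varepsilon\mathcal N+C_1.
\]
Since $g_\flat$ has spectrum in a fixed compact set, $g_\flat^*(t)^2\le C\int\langle t-s\rangle^{-6}|g_\flat(s)|^2ds$. Also $\langle t/R\rangle^{-4}\le C\langle s/R\rangle^{-4}\langle t-s\rangle^4$, and $g_\flat$ is bounded. Hence $\|\chi g_\flat^*\|_2\le C\|\chi g_\flat\|_2+C_1$.

Now \eqref{l1} yields $\mathcal N\le C\varepsilon\mathcal N+C_1$. Absorb the first term and let $R\to\infty$.
\end{proof}

\section{Scattering asymptotics in $L^2$}\label{s5}

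\subsection{A criterion}

\begin{lemma}\label{crit}
Let $\chi$ be smooth, equal to $0$ for very negative $t$ and to $1$ for large $t$. Suppose that $\chi q=q_1+\dot Y$, with $Y$ bounded and $\int_{-T}^T|q_1|^2dt=o(T^{1/2})$ as $T\to\infty$. Then $\|r(t)\|_2\to0$.
\end{lemma}

\begin{proof}
The limit \eqref{mass} exists, and $\tilde r\to0$ in $L^2(\lambda,\infty)$ for each $\lambda>0$. So it suffices to show that
\begin{equation}\label{goal}
\lim_{\lambda\to0}\,\limsup_{T\to\infty}\frac1T\int_T^{2T}\!\!\int_0^\lambda|\tilde v|^2\,dk\,dt=0.
\end{equation}
Let $t\in[T,2T]$, and fix $t_1$ beyond which $\chi=1$. For $k\le T^{-1/2}$,
\[
|\tilde v(k,t)|\le|\tilde v(k,t_1)|+k\Big|\int_{t_1}^te^{ik^2s}(q_1+\dot Y)\,ds\Big|\le|\tilde v(k,t_1)|+k\,o(T^{3/4}).
\]
These frequencies therefore contribute $o(1)$ to \eqref{goal}.

For $k\ge T^{-1/2}$ we use Lemma \ref{free}, which reduces the matter to $w$. Write $q_+=q_2+\dot Y$ with $q_2=q_1-q_-$. Since $q_-\in L^4$, the function $q_2$ satisfies the same bound as $q_1$. The kernel of $\vartheta(D/k^2)$ decays rapidly at the scale $k^{-2}\le T$. Hence
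\[
\int_T^{2T}|\vartheta(D/k^2)q_2|^2dt=o(T^{1/2})\quad\text{uniformly in }k.
\]
Moreover $\tau\vartheta(\tau)$ is the Fourier transform of a finite measure, so $|\vartheta(D/k^2)\dot Y|\le Ck^2$. Thus
\[
\frac1T\int_T^{2T}\!\!\int_{T^{-1/2}}^\lambda|w|^2\,dk\,dt\le o(T^{-1/2})\int_{T^{-1/2}}^\infty\frac{dk}{k^2}+C\lambda^3=o(1)+C\lambda^3.
\]
Since $F\in L^2$, \eqref{goal} follows.
\end{proof}

\subsection{Proof of part (b) when $\omega_\infty>0$}
Take $\chi=\chi_0$. The function $(1-\zeta(D))(\chi q)$ is the derivative of a bounded function, because $(1-\zeta)/\tau$ has an integrable kernel. By \eqref{hN} and Proposition \ref{L2},
\[
\zeta(D)(\chi q)(t)=\chi(t)\,[\zeta(D)Q_{\mu(t)}](0)+f(t),\qquad f\in L^2.
\]
In the nonresonant case the first term on the right vanishes. In the threshold case it is $O(\rho)$, which lies in $L^4$ by Propositions \ref{local} and \ref{L2}. In the resonant case it equals $\chi y$. Put
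\[
Y_1=\frac{y}{i(\kappa^2+t^{-1/3})}.
\]
By \eqref{y}, $Y_1$ is bounded and $|y-\dot Y_1|\le C(t^{-1/3}+t^{1/6}d)$. The square of this bound has integral $O(T^{1/3})$ over $[T_0,T]$. In every case Lemma \ref{crit} applies. \qed

\subsection{Proof of part (b) for finite variance}
We may assume $\omega_\infty=0$, so that $q(t)\to0$. Let $j=\Im(\bar vv_x)$. We use the continuity equation $\partial_t|v|^2=-2j_x$ and the local virial identity of \cite[\S2]{HL}. For smooth odd $b$ with bounded derivatives, the latter reads
\begin{equation}\label{vir}
\frac d{dt}\int bj=2\int b'|v_x|^2-\frac12\int b'''|v|^2-b'(0)|q|^{2\sigma+2}.
\end{equation}
Put
\[
K=\Big\|v_x-\frac{ix}{2t}v\Big\|_2^2,\qquad H=K-\frac{|q|^{2\sigma+2}}{1+\sigma},\qquad N(t)=\frac1{t^2}\int_0^ts|q|^{2\sigma+2}ds.
\]
With $b=x$, \eqref{vir} and energy conservation give the pseudoconformal law
\[
H=\frac{\|xv(0)\|_2^2}{4t^2}-\frac{1-\sigma}{1+\sigma}N,\qquad t\dot H=-2K+|q|^{2\sigma+2}.
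\]
In particular $H\to0$ and $K\le|q|^{2\sigma+2}+Ct^{-2}$.

Now let $b=\sqrt t\arctan(x/\sqrt t)$, $\tilde\jmath=j-\frac x{2t}|v|^2$ and $\mathcal A=\int b\tilde\jmath$. Then $|\mathcal A|\le C\sqrt{tK}$, and
\begin{align*}
\dot{\mathcal A}&=2\int b_x\Big|v_x-\frac{ix}{2t}v\Big|^2-|q|^{2\sigma+2}-\frac12\int b_{xxx}|v|^2+\int\Big(b_t+\frac{xb_x-b}t\Big)\tilde\jmath\\
&\le-t\dot H+C\big(t^{-1}+t^{-1/2}K^{1/2}\big).
\end{align*}
Dividing by $t$ and integrating over $[T,\infty)$ gives, for $T\ge1$,
\[
N(T)\le C\Big(T^{-1}+T^{-1/2}K(T)^{1/2}+\int_T^\infty t^{-3/2}K^{1/2}dt\Big).
\]
Let $\bar N(T)=\sup_{t\ge T}N(t)<\infty$. The mean of $K$ on any interval $[t,2t]$ with $t\ge T$ is at most $C(\bar N(T)+T^{-2})$. Also $N(t)\ge N(T)/4$ on $[T,2T]$. Averaging the last inequality over $[T,2T]$ therefore bounds $N(T)$ by $C(T^{-1}+T^{-1/2}\bar N(T)^{1/2})$. This bound is nonincreasing in $T$, so it holds for $\bar N(T)$ as well. Thus $\bar N(T)\le C/T$.

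It follows that $\int_T^{2T}|q|^{2\sigma+2}\le C$. By H\"older's inequality, $\int_0^T|q|^2\le CT^{\sigma/(1+\sigma)}=o(T^{1/2})$. Lemma \ref{crit} applies with $Y=0$, and the Theorem is proved. \qed

\section{Appendices}
\renewcommand{\thesubsection}{\Alph{subsection}}

\subsection{The second harmonic at the threshold}\label{appA}
Let $\sigma=1/\sqrt2$, so that $a=1+\sqrt2$ and $b=-1$. The quantity $\alpha P_{-2}+\beta c_{-2}$, with symbols evaluated at $\omega-2\Omega$, equals $\rho^2\Gamma(\omega,\rho)$ for a smooth $\Gamma$. We show that $\Gamma(1,0)\ne0$.

The quadratic part of $|1+h|^{2\sigma}(1+h)$ is $\frac\sigma2[(1+\sigma)(h^2+2|h|^2)-(1-\sigma)\bar h^2]$. At $h=ae^{i\varphi}+be^{-i\varphi}$, its harmonics $\pm2$ are
\begin{align*}
N_2&=\tfrac\sigma2[(1+\sigma)(a^2+2ab)-(1-\sigma)b^2]=\tfrac12,\\
N_{-2}&=\tfrac\sigma2[(1+\sigma)(b^2+2ab)-(1-\sigma)a^2]=-\tfrac32-\sqrt2.
\end{align*}
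Identity \eqref{schur}, applied to $h(s)=\cU(\Omega s)-1$ at $\omega=1$, gives
\[
\Gamma(1,0)=\alpha(-1)N_{-2}+\sigma N_2=\tfrac1{2\sqrt2}-\big(\tfrac32+\sqrt2\big)\big(\sqrt3-1-\tfrac1{\sqrt2}\big)=0.28\ldots>0.
\]

\subsection{The frequency shift}\label{appB}
We prove that $\Omega_2(1,0,0)<0$ in the resonant case, where $\xi\le\frac12$. Put
\[
d_n(\Omega)=\frac1{\sqrt{1+n\Omega}-1},\qquad S=\tfrac12\big(\sqrt{1+2\xi}+\sqrt{1-2\xi}\big).
\]
Then $1/\sqrt2\le S<\sigma$ and
\begin{equation}\label{curve}
S^2(1-S^2)=\xi^2=4\sigma^2(1-\sigma^2).
\end{equation}
At $\Omega=\xi$ we have $d_1=a$, $d_{-1}=b$ and
\[
a+b=\frac1\sigma,\quad a-b=\frac{2(1+\sigma)}\xi,\quad ab=\frac{-1}{2\sigma(1-\sigma)},\quad d_2+d_{-2}=\frac1S,\quad d_2-d_{-2}=\frac{1+S}\xi.
\]
Write $|\cU|^{2\sigma}=1+2\rho\cos\varphi+\rho^2(w_0+2w_2\cos2\varphi)+O(\rho^3)$. For $|n|\le2$, the profile equations are $\sqrt{1+n\Omega}\,c_n=P_n$. When $m=2$ and $n=-2$, the square root is replaced by $\kappa=0$, which is its value at $\rho=0$. These equations give $w_0=-1/\sigma$ and
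\begin{align*}
c_2/c_0&=a_2\rho^2+O(\rho^3),\qquad a_2=d_2(w_2+a),\\
c_{-2}/c_0&=b_2\rho^2+O(\rho^3),\qquad b_2=d_{-2}(w_2+b),\\
c_1/c_0&=\rho\,d_1(\Omega)+\rho^3a(w_0a+w_2b+a_2)+O(\rho^4),\\
c_{-1}/c_0&=\rho\,d_{-1}(\Omega)+\rho^3b(w_0b+w_2a+b_2)+O(\rho^4).
\end{align*}
We insert them in $\log|\cU|^{2\sigma}=\sigma(\log\cU+\log\bar\cU)$. The second harmonic gives $w_2-\frac12=\sigma[a_2+b_2-\frac12(a^2+b^2)]$. By \eqref{curve}, this means
\[
w_2=\frac{S(1+S)^2-2\sigma(1+\sigma)}{2S(1+S)(S-\sigma)}.
\]
The first harmonic, at order $\rho^3$, gives $\sigma\,(d_1+d_{-1})'(\xi)\,\Omega_2=C_0$, where
\[
C_0=1-w_0-w_2-\sigma\big[w_0(a^2+b^2)+2w_2ab+(a-b)(a_2-b_2)+ab(a+b)\big].
\]
The function $d_1+d_{-1}=2/(\sqrt{1+\Omega}+\sqrt{1-\Omega})$ has positive derivative, so it remains to show that $C_0<0$. Substituting the values above and using \eqref{curve},
\[
2\sigma(1-\sigma)C_0=w_2(2\sigma^2-1-S)+3-2\sigma^2+\frac{3-S}{2\sigma}-\frac{1+\sigma}S=\frac{(1-\sigma^2)\,\Pi}{\sigma(1+S)^2(S-\sigma)},
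\]
where, with $x=1-\sigma$ and $y=1-S$,
\[
\Pi=(4y^2-14xy+8x^2)+(8x^2y-4x^3)+xy^3-y^2(y+2x^2).
\]
By \eqref{curve} and $S<\sigma$, we have $0<4x\le y<0.3$. So the first bracket is at least $y^2$, the next two terms are positive, and $y+2x^2<1$. Hence $\Pi>0$, and $C_0<0$ because $S<\sigma$.

\end{document}
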